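\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{mathtools,amssymb}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cD{\mathcal D}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cN{\mathcal N}
\newcommand\DN{\mathrm{DN}}
\newcommand\one{\mathbf 1}
\renewcommand\i{\mathrm{i}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dist}{dist}
\let\epsilon=\varepsilon

\title[Deficiency and minimality of equipartitions]{Deficiency and minimality of\\ pair compatible equipartitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

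\begin{document}

\begin{abstract}
Helffer and Persson Sundqvist expressed the deficiency of a pair compatible planar equipartition through the Morse index of a Dirichlet-to-Neumann operator, and asked how zero deficiency is related to minimality. We prove their formula in all dimensions, without the compatibility condition, and identify the deficiency with the Morse index of the energy among all partitions. Zero deficiency is equivalent to local minimality if the eigenvalue is simple, but not in general.

If the one-sided Dirichlet-to-Neumann operators are non-negative, the partition is a global minimizer. A version of this criterion for dihedral symmetry proves the conjectured description of the minimal $3$-partitions of the square, and gives a minimal $3$-partition of every regular polygon.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main goals}
Let $\Omega\subset\R^n$, $n\geq2$, be bounded, open and connected, and let $k\geq2$. A \emph{$k$-partition} is a family $\cD=\{D_i\}_{i=1}^k$ of disjoint, non-empty, connected open subsets of $\Omega$, called cells. Its energy is the largest of their Dirichlet ground state energies,
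\[
\Lambda(\cD)=\max_i\lambda_1(D_i),\qquad\text{and}\qquad \mathfrak L_k(\Omega)=\inf_{\cD}\Lambda(\cD).
\]
We say that $\cD$ is \emph{minimal} if $\Lambda(\cD)=\mathfrak L_k(\Omega)$. It is \emph{locally minimal} if $\Lambda(\cD')\geq\Lambda(\cD)$ for all $k$-partitions $\cD'$ for which the measure $\sum_i|D_i\triangle D_i'|$ is small enough. Nothing is assumed about the regularity or the topology of $\cD'$.

In the plane, a minimal partition is an \emph{equipartition}, that is, all $\lambda_1(D_i)$ agree, and it satisfies a pair compatibility condition (PCC). A bipartite partition is minimal exactly when it is the nodal partition of a Courant sharp eigenfunction~\cite{HHT}. Our aim is to read off local and global minimality from Dirichlet-to-Neumann operators without assuming that the partition is bipartite.

\subsection{The index formula of Helffer--Persson Sundqvist}
Let $\cD$ be a planar equipartition with energy $\lambda$. Denote by $T$ the Aharonov--Bohm operator with flux $\pi$ at the points where an odd number of boundary arcs meet, and by $\DN(\mu)$ the associated two-sided Dirichlet-to-Neumann operator at energy $\mu$. The \emph{deficiency} of $\cD$ is
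\begin{equation}\label{eq:def}
\Def(\cD)=\#\{\text{eigenvalues of $T$ below $\lambda$}\}+1-k .
\end{equation}
We write $\Mor$ for the Morse index. The following theorem extends the formula of \cite{CJM,BCM} for nodal partitions.

\begin{theorem}[\cite{HS}]\label{thm:HS}
If $\Omega\subset\R^2$ is simply connected and $\cD$ is a regular equipartition with the PCC, then for small $\epsilon>0$
\begin{equation}\label{eq:HS}
\Def(\cD)=1-\dim\ker(T-\lambda)+\Mor\DN(\lambda+\epsilon).
\end{equation}
\end{theorem}

The parameter $\epsilon$ was removed in~\cite{BCHS}. In \cite{BCCKM}, which extends~\cite{BKS}, it is shown on surfaces that $\Def(\cD)$ is the Morse index of the energy among equipartitions diffeomorphic to $\cD$. Moreover, $\Def(\cD)=0$ if and only if $\cD$ is minimal within a certain homological class \cite{BCCM,BCCKM}. In general this class contains no neighborhood of $\cD$, since it does not allow the odd points to move freely. Thus the question in~\cite{HS} about the link between zero deficiency and minimality has remained open, even locally.

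Few non-bipartite minimal partitions are known. The main examples are the three lunes of the sphere~\cite{HHT2}, the strips of thin tori \cite{HH,BL}, and the three sectors of the disk, which Sundqvist~\cite{Su} recently obtained by transplantation to the sphere.

\subsection{New results}
We work with \emph{almost regular} partitions, whose boundary set is smooth outside a set of capacity zero. For them, $T$ and $\DN(\mu)$ make sense in every dimension; the definitions are in Section~\ref{sec:defs}.

\begin{theorem}\label{thm:index}
Let $\cD$ be an almost regular $k$-equipartition with energy $\lambda$. Put $\iota=1$ if $\cD$ satisfies the PCC, and $\iota=0$ otherwise. Then \eqref{eq:HS} holds for small $\epsilon>0$, and
\[
\Def(\cD)=1-\iota+\Mor\DN(\lambda),\qquad \dim\ker(T-\lambda)=\iota+\dim\ker\DN(\lambda).
\]
\end{theorem}

For planar regular partitions with $\iota=1$, this is the result of~\cite{BCHS}. In Theorem~\ref{thm:hessian} we compute the second variation of the energy among \emph{all} competitors, and find that its Morse index is $\Def(\cD)$. This has the following consequence.

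\begin{theorem}\label{thm:local}
Let $\cD$ be an almost regular $k$-equipartition with energy $\lambda$.
\begin{enumerate}[(a)]
\item If $\cD$ is locally minimal, then $\Def(\cD)=0$.
\item If $\Def(\cD)=0$ and $\lambda$ is a simple eigenvalue of $T$, then $\cD$ is locally minimal. More precisely, there are $c,\delta>0$ such that
\[
\Lambda(\cD')\geq\lambda+c\,d^2\qquad\text{whenever }\sum\nolimits_i|D_i\triangle D_i'|<\delta,
\]
where $d$ is the distance \eqref{eq:w} between the ground states of $\cD'$ and $\cD$.
\item Simplicity cannot be omitted in \textup{(b)}: there is a regular $3$-equipartition of a planar domain which has zero deficiency and is not locally minimal.
\end{enumerate}
\end{theorem}

On surfaces, (a) is contained in \cite{BCCKM}. By (c), zero deficiency alone does not imply minimality, but a stronger form of it does. The operator $\DN(\lambda)$ is a sum of one-sided operators $\DN_i(\lambda)$, one for each cell. Under the PCC, zero deficiency says that this sum is non-negative.

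\begin{theorem}\label{thm:global}
Let $\cD$ be an almost regular $k$-equipartition with energy $\lambda$ that satisfies the PCC. If $\DN_i(\lambda)\geq0$ for every $i$, then $\cD$ is minimal. The hypothesis holds if and only if, in each $D_i$, the second eigenvalue with Neumann condition on $\partial D_i\cap\Omega$ and Dirichlet condition on $\partial\Omega$ is at least $\lambda$.
\end{theorem}

In a symmetric domain we can cut along the mirrors instead, and then the cells need not be known. Let $(r,\theta)$ be polar coordinates in the first two variables. Assume that $\Omega$ is invariant under the dihedral group generated by the reflections in the mirrors $\theta=0$ and $\theta=\pi/N$, where $N\geq k$. Put $W=\Omega\cap\{0<\theta<\pi/N\}$ and $\gamma=k\pi/(2N)$. Let $\mu_2$ be the second Dirichlet eigenvalue of $\Omega$ on invariant functions, and let
\begin{equation}\label{eq:bloch}
\lambda_*=\min\frac{\int_W|\nabla\Psi|^2}{\int_W|\Psi|^2},
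\end{equation}
where the minimum is over complex $\Psi\in H^1_0(\Omega)|_W$ such that $\Psi$ is real on $\theta=0$ and $e^{-\i\gamma}\Psi$ is real on $\theta=\pi/N$. We continue a minimizer $\Psi$ by reflections, so that $\Psi(\theta+2\pi)=(-1)^k\Psi(\theta)$, and set $\psi^t=\Im(e^{-\i t}\Psi)$.

\begin{theorem}\label{thm:dihedral}
If $\lambda_*\leq\mu_2$, then $\mathfrak L_k(\Omega)=\lambda_*$. If $\lambda_*<\mu_2$ and $\gcd(k,2N)=1$, then the minimal $k$-partitions are, up to null sets, exactly the nodal partitions of the functions $\psi^t$, $t\in\R$.
\end{theorem}

\begin{corollary}\label{cor:examples}
\begin{enumerate}[(a)]
\item For every regular $N$-gon, $\mathfrak L_3$ is the third eigenvalue of the Aharonov--Bohm operator with one pole at the center. If $3\nmid N$, and in particular for the square, the minimal $3$-partitions are exactly the nodal partitions of the eigenfunctions $\psi^t$. For the equilateral triangle, the three kites bounded by the apothems form a minimal partition.
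\item Three equal sectors are minimal for every circular annulus. For the annulus $a<r<1$, $k$ equal sectors are minimal if $k\leq2\sqrt3\,\pi a/(1-a)$.
\item On the torus $\R/\Z\times\R/b\Z$, the $k$ equal strips of width $1/k$ are minimal if $b\leq2/k$.
\end{enumerate}
\end{corollary}

The description for the square was conjectured in \cite{BHV,BHHO}, and the candidate for the triangle is studied numerically in~\cite{BB}. Thin Dirichlet annuli with $k$ odd are mentioned as an open case in~\cite{HH}. For the torus with $k$ odd, the largest admissible $b$ is at most $2/\sqrt{k^2-1}$, with equality conjectured in~\cite{BL}. The previous lower bounds \cite{HH,BL} were smaller than $1/\sqrt{k^2-1}$. Theorem~\ref{thm:global} also gives a short new proof of the minimality result of~\cite{Su} for the disk.

Our global criteria are only sufficient. They do not decide the range $2/k<b\leq2/\sqrt{k^2-1}$ on the torus, nor the case of five sectors in the disk.

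\subsection{Outline}
Section~\ref{sec:defs} contains the definitions, and Section~\ref{sec:index} the proof of Theorem~\ref{thm:index}. In Section~\ref{sec:local} we compute the second variation and prove Theorem~\ref{thm:local}. The cutting constructions behind Theorems~\ref{thm:global} and~\ref{thm:dihedral} are in Section~\ref{sec:global}. The examples are worked out in Appendix~\ref{sec:examples}.

\section{Equipartitions: Notation and definitions}\label{sec:defs}

Norms and scalar products without subscript are those of $L^2(\Omega)$. Once an energy $\lambda$ is fixed, we write
\[
Q_E(f,g)=\int_E(\nabla f\cdot\nabla\bar g-\lambda f\bar g)\,dx,\qquad Q_E(f)=Q_E(f,f),
\]
and abbreviate $Q=Q_\Omega$ and $Q_i=Q_{D_i}$. Functions are real unless stated otherwise.

\subsection{Regularity assumptions}
Put $\Gamma=\Omega\setminus\bigcup_iD_i$. We call $\cD$ \emph{almost regular} if there is a relatively closed set $\Sigma\subset\Gamma$ of capacity zero such that, near each point of $\Gamma_0=\Gamma\setminus\Sigma$, the set $\Gamma$ is a smooth hypersurface separating two different cells. This covers the two-sided regular and weakly regular partitions of \cite{HS,BCHS}, and nodal partitions in every dimension.

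The set $\Omega_0=\Omega\setminus\Sigma$ is connected, and $H^1_0(\Omega_0)=H^1_0(\Omega)$. We denote by $\Gamma_{ij}$ the part of $\Gamma_0$ between $D_i$ and $D_j$, and put $\Gamma_i=\bigcup_j\Gamma_{ij}$.

\subsection{The partition Laplacian}
A function $f$ on $\bigcup_iD_i$ is a \emph{twisted} $H^1_{\mathrm{loc}}$ function if it is $H^1_{\mathrm{loc}}$ in each cell and $(\one_{D_i}-\one_{D_j})f$ is $H^1$ near each point of $\Gamma_{ij}$. Smooth twisted functions are defined in the same way. Let $\cH$ be the set of twisted $H^1_{\mathrm{loc}}$ functions with $|f|\in H^1_0(\Omega)$.

\begin{lemma}\label{lem:H}
With the norm $\|\nabla f\|$, $\cH$ is a Hilbert space that embeds compactly in $L^2(\Omega)$. The smooth twisted functions with compact support in $\Omega_0$ are dense in it.
\end{lemma}

\begin{proof}
We have $|\nabla f|=|\nabla|f||$ almost everywhere, and $|f+g|\leq|f|+|g|$ shows that $\cH$ is a vector space. If $f_\ell$ is bounded in $\cH$, then along a subsequence $f_\ell$ converges almost everywhere and locally weakly in $H^1$, while $|f_\ell|$ converges in $L^2(\Omega)$ and weakly in $H^1_0(\Omega)$. This gives compactness and completeness.

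Given $f\in\cH$, let $0\leq h_\ell\in C_c^\infty(\Omega_0)$ tend to $|f|$ in $H^1$. The truncation of $f$ at $\pm h_\ell$ has compact support. It differs from $f$ by a function with modulus $(|f|-h_\ell)^+$, and this tends to zero in $H^1$. It remains to mollify with a partition of unity.
\end{proof}

Let $T$ be the operator with form $\|\nabla f\|^2$ on $\cH$, and define $\Def(\cD)$ by \eqref{eq:def}. For regular planar partitions, $T$ is the partition Laplacian of \cite{BCHS,BCCKM}. It is unitarily equivalent to the Aharonov--Bohm operator through the gauge transformations in~\cite{HS}.

\subsection{Pair compatibility condition}
Let $\cD$ be an almost regular equipartition with energy $\lambda$, and let $u_i$ be a positive ground state of $D_i$, extended by zero. By Hopf's lemma $|\nabla u_i|>0$ on $\Gamma_i$. Green's formula gives
\begin{equation}\label{eq:green}
Q_i(u_i,f)=-M_i(f),\qquad M_i(f):=\int_{\Gamma_i}|\nabla u_i|\,f|_{D_i}\,ds,
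\end{equation}
for Lipschitz $f$ with compact support in $\Omega_0$. Applied to $|f|$, it shows that $M_i(|f|)\leq C\|\nabla f\|$. Hence \eqref{eq:green} extends to $f\in H^1_0(\Omega)$ and to $f\in\cH$.

We say that $\cD$ satisfies the \emph{PCC} if the $u_i$ can be normalized so that $|\nabla u_i|=|\nabla u_j|$ on every $\Gamma_{ij}$. This is called the strong PCC in~\cite{BCHS}. By \eqref{eq:green}, it means that $u=\sum_iu_i$ is an eigenfunction of $T$. We then assume $\|u\|=1$ and write $d\rho=|\nabla u|\,ds$ on $\Gamma_0$.

\subsection{Dirichlet-to-Neumann operators}
Let $\cH_0=\bigoplus_iH^1_0(D_i)$, and let $\cN_\mu$ consist of those $f\in\cH$ that solve $-\Delta f=\mu f$ in every cell. The quotient $\cN_\mu/(\cN_\mu\cap\cH_0)$ is the space of traces of these solutions. We define $\DN(\mu)$ through its form $\|\nabla f\|^2-\mu\|f\|^2$ on this quotient. By Green's formula, it pairs the trace with the two-sided normal derivative. This is the form used in \cite{HS} for $\mu=\lambda+\epsilon$ and in \cite{BCHS} for $\mu=\lambda$.

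Similarly, $\DN_i(\lambda)$ is the form $Q_i$ on those $f\in H^1_0(\Omega)$ that solve $-\Delta f=\lambda f$ in $D_i$. Such solutions satisfy $M_i(f)=0$. By the Fredholm alternative, every $f$ with $M_i(f)=0$ is the $Q_i$-orthogonal sum of a solution and an element of $H^1_0(D_i)$. Hence $\DN_i(\lambda)\geq0$ means that
\begin{equation}\label{eq:onesided}
Q_i(f)\geq0\quad\text{for all $f\in H^1_0(\Omega)$ with $M_i(f)=0$.}
\end{equation}

\subsection{Segregated functions}
A tuple $v=(v_1,\dots,v_k)$ of non-negative functions in $H^1_0(\Omega)$ is \emph{segregated} if $v_iv_j=0$ for $i\neq j$. The ground states of any $k$-partition form such a tuple. As in \cite{CTV}, we put $\hat v_i=v_i-\sum_{j\neq i}v_j$. For $i\neq j$ and complex numbers $\xi_i$ of modulus one,
\begin{equation}\label{eq:seg}
\hat v_i+\hat v_j\leq0,\qquad Q_E\Bigl(\sum_i\xi_iv_i\Bigr)=\sum_iQ_E(v_i)=:Q_E(v).
\end{equation}
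One may think of $v$ as a map into a tree with $k$ legs, as in~\cite{CL}.

\section{The index formula}\label{sec:index}

We compare Morse indices directly, in the spirit of Friedlander's counting argument~\cite{Fr}. Let $U$ be the span of $u_1,\dots,u_k$, and put
\[
U^Q=\{f\in\cH:Q(u_i,f)=0\text{ for all }i\},\qquad \cK=\{f\in U^Q: f\perp U\text{ in }L^2\}.
\]

\begin{proof}[Proof of Theorem~\ref{thm:index}]
Write $m=\dim\ker(T-\lambda)$, and let $\Mor Q$ be the index of $Q$ on $\cH$. For small $\epsilon>0$, the form $\|\nabla f\|^2-(\lambda+\epsilon)\|f\|^2$ has index $\Mor Q+m$ on $\cH$. On $\cH_0$ it is invertible with index $k$, so $\cH=\cH_0\oplus\cN_{\lambda+\epsilon}$, and this sum is orthogonal for the form. Therefore $\Mor Q+m=k+\Mor\DN(\lambda+\epsilon)$, which is \eqref{eq:HS}.

By \eqref{eq:green}, $\sum_ic_iu_i\in\ker(T-\lambda)$ if and only if $c_i|\nabla u_i|=c_j|\nabla u_j|$ on every $\Gamma_{ij}$. Since $\Omega_0$ is connected, the space $U_0=U\cap\ker(T-\lambda)$ has dimension $\iota$. Write $U=U_0\oplus U_1$, and choose $Z\subset\cH$ of dimension $k-\iota$ which $Q$ puts in duality with $U_1$. As $Q$ vanishes on $U_1$, it is non-degenerate on $U_1\oplus Z$, with index $k-\iota$.

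On the $Q$-orthogonal complement $Y$ of $U_1\oplus Z$, the form $Q$ therefore has index $\Mor Q-k+\iota$ and nullity $m$. Moreover $U^Q=U_1\oplus Y$. On $U^Q/U\simeq\cK$ we thus obtain
\begin{equation}\label{eq:K}
\Mor(Q|_\cK)=\Def(\cD)-1+\iota,\qquad\dim\ker(Q|_\cK)=m-\iota .
\end{equation}
Finally, $Q$ is coercive on $P=\cH_0\cap U^\perp$. Hence $U^Q=P\oplus\cN_\lambda$ is a $Q$-orthogonal sum, and $\cN_\lambda\cap\cH_0=U$. So $\DN(\lambda)$ has the same index and nullity as $Q|_\cK$.
\end{proof}

\section{The second variation among all partitions}\label{sec:local}

\subsection{An identity}
Assume that $\cD$ satisfies the PCC. The \emph{displacement} of a segregated tuple $v$ is the function $w$ given by
\begin{equation}\label{eq:w}
w=\hat v_i-u_i\ \text{ in }D_i,\qquad\text{and we put}\quad d(v)=\|w\|.
\end{equation}
Note that $|w|=\sum_i|v_i-u_i|\in H^1_0(\Omega)$. Let $[w]$ be the sum of the two traces of $w$ on $\Gamma_0$. It vanishes exactly when $w\in\cH$.

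\begin{lemma}\label{lem:identity}
For every segregated $v$,
\[
Q(v)=Q(w)+2\int_{\Gamma_0}|[w]|\,d\rho,
\]
where $Q(w)=\sum_iQ_i(w)$.
\end{lemma}

\begin{proof}
By \eqref{eq:seg} and \eqref{eq:green}, $Q_i(v)=Q_i(\hat v_i)=Q_i(w)-2M_i(\hat v_i)$. We sum over $i$, and use that $[w]=\hat v_i+\hat v_j\leq0$ on $\Gamma_{ij}$.
\end{proof}

The last term is of first order in $w$ and has a sign. This is what controls changes of topology.

\subsection{The second variation}
A \emph{state} is a segregated $v$ with $\|v_i\|=\|u_i\|$ for all $i$. Its energy is $\Lambda(v)=\max_i\|\nabla v_i\|^2/\|v_i\|^2$. The normalized ground states of a partition $\cD'$ form a state with energy $\Lambda(\cD')$.

\begin{theorem}\label{thm:hessian}
Let $\cD$ be an almost regular equipartition with the PCC.
\begin{enumerate}[(i)]
\item Let $v^\ell$ be states with displacements $w^\ell$ and $0<d_\ell=d(v^\ell)\to0$. If
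\[
\kappa=\liminf_{\ell\to\infty}\frac{\Lambda(v^\ell)-\lambda}{d_\ell^2}<+\infty,
\]
then a subsequence of $w^\ell/d_\ell$ converges in $L^2$ to some $z\in\cK$ with $Q(z)\leq\kappa$.
\item For each $z\in\cK$ with $\|z\|=1$, there are states with $d_\ell\to0$ such that $w^\ell/d_\ell\to z$ in $L^2$ and $(\Lambda(v^\ell)-\lambda)/d_\ell^2\to Q(z)$. The sets $\{v_i^\ell>0\}$ form partitions that converge to $\cD$ in measure.
\end{enumerate}
\end{theorem}

By \eqref{eq:K}, this second variation has Morse index $\Def(\cD)$. In particular, whatever the multiplicity of $\lambda$, we have $\Def(\cD)=0$ if and only if $\Lambda(v)\geq\lambda-o(d(v)^2)$.

\begin{proof}
(i) Pass to a subsequence that realizes $\kappa$. For $t\in\R^k$, let $d_\ell z_\ell^t$ be the displacement of the tuple $\bigl((1+t_id_\ell)v_i^\ell\bigr)_i$. Lemma~\ref{lem:identity} gives
\begin{equation}\label{eq:bound}
Q(z_\ell^t)+\frac2{d_\ell}\int_{\Gamma_0}|[z^t_\ell]|\,d\rho\leq\frac{\Lambda(v^\ell)-\lambda}{d_\ell^2}\sum_i(1+t_id_\ell)^2\|u_i\|^2\longrightarrow\kappa .
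\end{equation}
For $t=0$ we have $\|z_\ell^0\|=1$. So $\kappa\geq-\lambda$, the functions $z_\ell^0$ are bounded in each $H^1(D_i)$, and $|z_\ell^0|$ is bounded in $H^1_0(\Omega)$. As in Lemma~\ref{lem:H}, a subsequence converges in $L^2$ to some $z$ with $|z|\in H^1_0(\Omega)$. Since $[z_\ell^0]\to0$ in $L^1_{\mathrm{loc}}(\Gamma_0)$, we have $z\in\cH$.

Next, $z_\ell^t\to z+\sum_it_iu_i$ in $L^2$. By \eqref{eq:bound} and lower semicontinuity,
\[
Q(z)+2\sum_it_iQ(u_i,z)\leq\kappa\qquad\text{for all }t\in\R^k.
\]
Hence $z\in U^Q$ and $Q(z)\leq\kappa$. Finally, for any state,
\[
\langle w,u_i\rangle=-\tfrac12\|v_i-u_i\|^2-\sum_{j\neq i}\langle v_j,u_i\rangle=O(d(v)^2),
\]
because $u_i\sum_{j\neq i}v_j\leq w^2/4$. Thus $z\in\cK$.

(ii) The space $\cK$ is defined by finitely many continuous linear conditions. By Lemma~\ref{lem:H} and a diagonal argument, we may therefore assume that $z$ is smooth, with compact support in $\Omega_0$. The map $f\mapsto(Q(u_i,f))_i$ has rank $k-1$, and its range is $\Pi=\{x\in\R^k:\sum_ix_i=0\}$. Choose a space $Z$ of smooth, compactly supported twisted functions that it maps bijectively onto $\Pi$.

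For small $h\in\R z+Z$, the zero set of $u+h$ in $\Omega_0$ is a normal graph over $\Gamma_0$. Its height, measured outwards from $D_i$, is $h|_{D_i}/|\nabla u|+O(\|h\|^2)$. The nodal domains $D_i(h)$ are diffeomorphic to the $D_i$, and the functions $v_i(h)=|u+h|\one_{D_i(h)}$ form a segregated tuple with displacement $h$. The functions $G_i(h)=Q(v_i(h))$ are smooth and vanish at $0$. They satisfy
\[
\sum_iG_i(h)=Q(u+h)=Q(h),\qquad dG_i(0)h=2Q(u_i,h)+M_i(h)=Q(u_i,h),
\]
where the term $M_i(h)$ comes from the motion of the boundary.

We apply the implicit function theorem to the $\Pi$-valued map with components $G_i(h)-\|u_i\|^2Q(h)$. Since $z\in U^Q$, it has a curve of zeros $h=tz+O(t^2)$. Since $z\perp u_i$, we have $\|v_i(h)\|=\|u_i\|+O(t^2)$ along this curve. After normalization we obtain states with displacement $tz+O(t^2)$ and energy $\lambda+t^2Q(z)+o(t^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}\,(a) and (b)}
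(a) Suppose that the PCC fails. Then the map
\[
C_c^\infty(\Omega_0;\R^n)\ni X\mapsto\Bigl(\int_{\Gamma_i}|\nabla u_i|^2X\cdot\nu_i\,ds\Bigr)_{i=1}^k,
\]
where $\nu_i$ is the outward normal, is onto $\R^k$. Indeed, a vector $c\neq0$ orthogonal to its range would satisfy $c_i|\nabla u_i|^2=c_j|\nabla u_j|^2$ on every $\Gamma_{ij}$, and this gives the PCC. By Hadamard's formula, the flow of some $X$ lowers all $\lambda_1(D_i)$.

If the PCC holds and $\Def(\cD)>0$, then \eqref{eq:K} gives a unit vector $z\in\cK$ with $Q(z)<0$. Theorem~\ref{thm:hessian}(ii) yields nearby partitions with lower energy.

(b) By Theorem~\ref{thm:index} the PCC holds, and by \eqref{eq:K} the form $Q$ is positive definite on $\cK$. If the claim fails, there are partitions $\cD^\ell\to\cD$ in measure whose ground states satisfy $\Lambda(v^\ell)<\lambda+d_\ell^2/\ell$. In particular $d_\ell>0$. Any weak $H^1$ limit of $v_i^\ell$ vanishes outside $D_i$, and so belongs to $H^1_0(D_i)$. It has norm $\|u_i\|$ and Rayleigh quotient at most $\lambda$, so it equals $u_i$. Thus $d_\ell\to0$, and Theorem~\ref{thm:hessian}(i) gives a unit vector $z\in\cK$ with $Q(z)\leq0$. This is a contradiction.\qed

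\subsection{Proof of Theorem~\ref{thm:local}\,(c)}
We join a disk to an annulus by six thin channels,
\[
\Omega=\{r<a\}\cup\{2<r<3\}\cup\{r<3,\ \dist(\theta,\tfrac\pi3\Z)<\delta\},
\]
and let $\cD$ consist of the three sectors $|\theta-2\pi j/3|<\pi/3$. By symmetry, $\cD$ is a regular equipartition with the PCC. We identify $T$ with the Laplacian on functions satisfying $f(\theta+2\pi)=-f(\theta)$. These split into classes according to the angular momentum $s\in\frac12+\Z$ modulo $6$.

The eigenvalues are continuous in $a$. As $\delta\to0$, the eigenvalues and eigenfunctions in each class converge to those of the disjoint union of the disk and the annulus. Indeed, weak $H^1$ limits vanish outside these two smooth sets.

\emph{Choice of the parameters.} The annulus has ground state energy $\pi^2$ for $s=\pm\frac12$, and $\alpha\in(\pi^2,\pi^2+\frac12)$ for $s=\pm\frac32$. The disk has ground state energy $\pi^2/a^2$ for $s=\pm\frac12$. For $a_0=\pi/\sqrt\alpha$, the limit spectrum thus begins with $\pi^2$ twice and $\alpha$ four times, and all other eigenvalues are larger.

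For $a$ near $a_0$ and $\delta\to0$, the energy $\lambda$ of $\cD$ tends to $\alpha$, and the second eigenvalue in the class $\frac12$ tends to $\pi^2/a^2$. By the intermediate value theorem, these two numbers agree for some $(a,\delta)$ arbitrarily close to $(a_0,0)$. Then $\lambda$ has four independent eigenfunctions: $u$, its rotation by $\pi/3$, and one in each of the classes $\pm\frac12$. Hence $\lambda$ is the third to the sixth eigenvalue of $T$, and $\Def(\cD)=0$.

\emph{A better partition.} The eigenfunctions that are even in $\theta$ solve the mixed problem in $\Omega^+=\Omega\cap\{0<\theta<\pi\}$, with Neumann condition on $\theta=0$ and Dirichlet condition elsewhere. Exactly one of the first two eigenfunctions of $T$ is even, so $\lambda$ is the second eigenvalue of this problem. One eigenfunction for $\lambda$ is $u=u_1-u_2$. Another one, $g$, comes from the classes $\pm\frac12$ and is close to the even ground state of the disk.

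Near the origin, both have expansions in the functions $J_s(\sqrt\lambda r)\cos s\theta$, $s=\frac12,\frac32,\dots$. The coefficient with $s=\frac12$ vanishes for $u$, and we may assume that it is positive for $g$. Put $f=u+tg$ with $t>0$ small. Since $|\cos s\theta|\leq2s\cos(\theta/2)$, we have $f>0$ in $B\cap\Omega^+$ for a small disk $B$ about the origin. Also $f>0$ on the whole segment $\theta=0$, $0<r<3$. Indeed, $u$ and $g$ are positive there near $r=0$, and $|g|\leq Cu$ on the rest of it by Hopf's lemma.

By Courant's theorem, the sets $\{f>0\}$ and $\{f<0\}$ in $\Omega^+$ are connected. Let $D_2'=\{f<0\}$, and let $D_3'$ be its mirror image. Both have ground state energy $\lambda$. Let $D_1'$ be the union of $\{f>0\}$, its mirror image, the segment $\theta=0$, and $B$. The even extension of $f^+$ belongs to $H^1_0(D_1')$ and has Rayleigh quotient $\lambda$. It vanishes on $B\cap\{\theta=\pi\}$, so it is not a ground state, and $\lambda_1(D_1')<\lambda$.

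Now give to $D_2'$ a small disk about a regular point of the nodal line of $f$, remove its closure from $D_1'$, and do the same for $D_3'$. If the disks are small enough, all three eigenvalues are below $\lambda$. As $t\to0$, these partitions converge to $\cD$ in measure.\qed

\section{The cutting constructions}\label{sec:global}

To prove that $\mathfrak L_k(\Omega)\geq\lambda$, it is enough to find, for every segregated $v$, a point $c$ of the simplex $S=\{c\in[0,1]^k:\sum_ic_i=1\}$ such that
\begin{equation}\label{eq:goal}
Q(cv)=\sum_ic_i^2Q(v_i)\geq0,\qquad\text{where } cv=(c_1v_1,\dots,c_kv_k).
\end{equation}
We write $\hat v_i^c=c_iv_i-\sum_{j\neq i}c_jv_j$. The weights $c$ come from a classical form of the Knaster--Kuratowski--Mazurkiewicz lemma~\cite{KKM}. A different topological argument was used for the sphere in~\cite{HHT2}.

\begin{lemma}\label{lem:KKM}
If closed sets $A_1,\dots,A_k$ cover $S$ and $A_i\supset\{c_i=0\}$ for all $i$, then they have a common point.
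\end{lemma}

\begin{proof}
Otherwise the normalized vector $(\dist(c,A_i))_i$ defines a continuous map $S\to S$. It sends each face into itself, so it is onto. But its image lies in $\partial S$, since the $A_i$ cover $S$.
\end{proof}

We also use the following elementary fact. Let $M$ be a positive linear functional with $M(\hat v_i^c)\leq0$ for all $i$. Then the numbers $c_iM(v_i)$ are the side lengths of a closed, possibly degenerate, polygon. Hence there are complex $\xi_i$ with
\begin{equation}\label{eq:polygon}
|\xi_i|=1,\qquad M\Bigl(\sum_i\xi_ic_iv_i\Bigr)=0 .
\end{equation}

\subsection{Cutting along the boundary set}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $v$ be segregated, and put
\[
A_i=\{c\in S:M_a(\hat v_i^c)\leq0\text{ for }a=1,\dots,k\}.
\]
These sets are closed, and $A_i\supset\{c_i=0\}$. Suppose that some $c$ lies in none of them. For each $i$ there is then an index $a$ with $M_a(\hat v_i^c)>0$. By \eqref{eq:seg}, different $i$ give different $a$. After relabelling $v$ and $c$, we may assume that $a=i$. The PCC and \eqref{eq:seg} now give
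\[
0<\sum_iM_i(\hat v_i^c)=\sum_{i<j}\int_{\Gamma_{ij}}(\hat v_i^c+\hat v_j^c)\,d\rho\leq0,
\]
which is absurd. So the $A_i$ cover $S$, and they have a common point $c$.

For each $a$, choose phases as in \eqref{eq:polygon} with $M=M_a$, and put $f=\sum_i\xi_ic_iv_i$. Applying \eqref{eq:onesided} to $\Re f$ and $\Im f$, we get $Q_a(cv)=Q_a(f)\geq0$. Summing over $a$ proves \eqref{eq:goal}.

It remains to check the last assertion, namely that \eqref{eq:onesided} is equivalent to $\Mor Q_i\leq1$. One direction is clear. For the other, suppose that $M_i(f)=0$ and $Q_i(f)<0$. Take $g$ with $M_i(g)>0$, and subtract a multiple of $f$ so that $Q_i(f,g)=0$. For small $\epsilon>0$, the function $u_i+\epsilon g$ is $Q_i$-orthogonal to $f$, and $Q_i(u_i+\epsilon g)<0$. Hence $\Mor Q_i\geq2$.
\end{proof}

\subsection{Cutting along the mirrors}
We turn to Theorem~\ref{thm:dihedral}, and take $\lambda=\lambda_*$ in the definition of $Q$. The faces $F_j=\Omega\cap\{r>0,\ \theta=j\pi/N\}$, $j\in\Z/2N\Z$, cut $\Omega$ into congruent connected wedges $W_j$, where $W_j$ lies between $F_j$ and $F_{j+1}$ and $W_0=W$. The axis $r=0$ has capacity zero. The number $\mu_2$ is the second eigenvalue of $W$ with Neumann condition on $F_0\cup F_1$.

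\subsubsection{The case $N=k$}
Here $\gamma=\pi/2$, and \eqref{eq:bloch} decouples. Thus $\lambda_*$ is the smaller of the ground state energies of $W$ with Dirichlet condition on one face and Neumann condition on the other. Say that it is attained with the Dirichlet condition on $F_0$. The faces with even index then bound an almost regular $k$-equipartition with the PCC and energy $\lambda_*$.

Consider the cell between $F_0$ and $F_2$, with Neumann condition on these two faces. Among functions that are odd about $F_1$, it has no eigenvalue below $\lambda_*$. Among even functions it has at most one, since $\mu_2\geq\lambda_*$. So Theorem~\ref{thm:global} applies. From now on we assume $N>k$, so that $0<\gamma<\pi/2$.

\subsubsection{The ground state in a wedge}
Let $\beta$ be the continuous $\pi$-periodic function with $\beta(s)=s$ on $[0,\gamma]$ that is affine on $[\gamma,\pi]$. The map $\varrho e^{\i s}\mapsto\varrho e^{\i\beta(s)}$ of $\mathbb C$ is $1$-Lipschitz, and it preserves the modulus and the boundary conditions in \eqref{eq:bloch}. We may therefore choose the minimizer so that $0\leq\arg\Psi\leq\gamma$ in $W$. (For related properties of such ground states, see~\cite{HHHN}.) In other words,
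\[
\psi_0=\Im\Psi\geq0,\qquad\psi_1=-\Im(e^{-\i\gamma}\Psi)\geq0 .
\]
Both functions solve $-\Delta\psi=\lambda_*\psi$ in $W$, and $\psi_j=0$ on $F_j$. The natural boundary conditions are
\begin{equation}\label{eq:natural}
\partial_\nu(\psi_1+\cos\gamma\,\psi_0)=0\ \text{ on }F_0,\qquad\partial_\nu(\psi_0+\cos\gamma\,\psi_1)=0\ \text{ on }F_1 .
\end{equation}
By reflection, $\psi_0$ and $\psi_1$ are smooth up to the faces. If one of them vanished identically, the other would contradict \eqref{eq:natural} and Hopf's lemma. So both are positive in $W$. The maximum principle, applied to the even extensions of the functions in \eqref{eq:natural}, gives $\psi_1>0$ on $F_0$ and $\psi_0>0$ on $F_1$.

It follows that the continued function $\Psi$ has no zeros off the axis. Its argument is a continuous map onto $\R/k\pi\Z$, which sends $W_j$ into $[j\gamma,(j+1)\gamma]$. For each $t$, the $k$ sets
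\[
E_i^t=\{t+(i-1)\pi<\arg\Psi<t+i\pi\}
\]
are open, disjoint and non-empty. On each of their components, $|\psi^t|$ is a Dirichlet ground state with energy $\lambda_*$. Hence $\mathfrak L_k(\Omega)\leq\lambda_*$.

\subsubsection{A lower bound in a wedge}
For $j=0,1$, define the positive functionals $L_j(f)=\int_{F_j}|\partial_\nu\psi_j|f\,ds$. By Green's formula and \eqref{eq:natural},
\begin{equation}\label{eq:green2}
Q_W(\psi_0,f)=-L_0(f)+\cos\gamma\,L_1(f),\qquad Q_W(\psi_1,f)=\cos\gamma\,L_0(f)-L_1(f).
\end{equation}
As with \eqref{eq:green}, this extends from $C_c^\infty(\Omega\cap\{r>0\})$ to $H^1_0(\Omega)$. The symmetry of $Q_W$ gives $L_0(\psi_1)=L_1(\psi_0)>0$, and we normalize $\Psi$ so that this number is $\sin\gamma$. We transport $L_0$ and $L_1$ by the group to functionals $L_j$ on all the faces $F_j$. Finally, put
\[
B(x,y)=\frac{\cos\gamma\,(|x|^2+|y|^2)-2\Re(x\bar y)}{\sin\gamma}.
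\]
This equals $\int_0^\gamma(|h'|^2-|h|^2)$ for the solution of $h''+h=0$ with $h(0)=x$ and $h(\gamma)=y$.

\begin{lemma}\label{lem:wedge}
If $\lambda_*\leq\mu_2$, then $Q_{W_j}(f)\geq B(L_jf,L_{j+1}f)$ for all complex $f\in H^1_0(\Omega)$. If $\lambda_*<\mu_2$, equality forces $f|_{W_j}$ to be a linear combination of $\Re\Psi$ and $\Im\Psi$.
\end{lemma}

\begin{proof}
We may take $j=0$ and $f$ real. With $x=L_0f$ and $y=L_1f$, write $f=f_0+g$, where $f_0=(x\psi_1+y\psi_0)/\sin\gamma$. Then $L_0g=L_1g=0$. By \eqref{eq:green2}, $g$ is $Q_W$-orthogonal to $\psi_0$ and $\psi_1$, and $Q_W(f_0)=B(x,y)$. In particular $Q_W(\psi_0+\psi_1)<0$. The min-max principle on the span of $\psi_0+\psi_1$ and $g$ now shows that $Q_W(g)\geq0$, and that $Q_W(g)>0$ if $\lambda_*<\mu_2$ and $g\not\equiv0$ in $W$.
\end{proof}

\subsubsection{Reduction to a circle}
Let $v$ be segregated and $c\in S$. Put
\[
y_{j,i}=L_j(\hat v_i^c),\qquad m_j=\max(0,y_{j,1},\dots,y_{j,k}),\qquad x_{j,i}=\max(y_{j,i},-m_j).
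\]
If $m_j=0$, all $x_{j,i}$ vanish. If $m_j>0$, then by \eqref{eq:seg} there is exactly one index $i$ with $y_{j,i}>0$, which we call \emph{dominant} at $j$. For this index $x_{j,i}=m_j$, and for the others $x_{j,i}=-m_j$.

On the circle $\R/k\pi\Z$, let $h_i$ be the continuous function with $h_i(j\gamma)=x_{j,i}$ that solves $h''+h=0$ on each arc $I_j=[j\gamma,(j+1)\gamma]$. Put $X_i=h_i^+$. These functions depend continuously on $c$. They are segregated, since $h_i+h_l\leq0$ for $i\neq l$. We claim that
\begin{equation}\label{eq:reduction}
Q_{W_j}(cv)\geq\sum_{l=1}^k\int_{I_j}(X_l'^2-X_l^2).
\end{equation}

Suppose first that $m_j>0$, with dominant index $i$. Then $\sum_lX_l=|h_i|$ on $I_j$, whichever index is dominant at $j+1$, and also if none is. So the right-hand side of \eqref{eq:reduction} is $B(m_j,x_{j+1,i})$. By \eqref{eq:seg} and Lemma~\ref{lem:wedge},
\[
Q_{W_j}(cv)=Q_{W_j}(\hat v_i^c)\geq B(m_j,y_{j+1,i})\geq B(m_j,x_{j+1,i}).
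\]
The last step holds because either $y_{j+1,i}=x_{j+1,i}$ or $y_{j+1,i}<x_{j+1,i}\leq0$, and $B(m_j,\cdot)$ is strictly decreasing on $(-\infty,0]$. The case $m_{j+1}>0$ is symmetric.

If $m_j=m_{j+1}=0$, all $X_l$ vanish on $I_j$. Choose $f=\sum_i\xi_ic_iv_i$ as in \eqref{eq:polygon} with $M=L_j$. Then
\[
Q_{W_j}(cv)=Q_{W_j}(f)\geq\cot\gamma\,|L_{j+1}f|^2\geq0 .
\]
This proves \eqref{eq:reduction}.

\subsubsection{Proof of Theorem~\ref{thm:dihedral}}
Let $A_i$ be the set of $c\in S$ for which $\{X_i>0\}$ has length at most $\pi$. It is closed by Fatou's lemma. It contains $\{c_i=0\}$, where $X_i=0$. The $A_i$ cover $S$, since the circle has length $k\pi$. At a common point $c$, the one-dimensional Poincar\'e inequality gives $\int(X_i'^2-X_i^2)\geq0$ for every $i$. Summing \eqref{eq:reduction} over $j$, we obtain \eqref{eq:goal}. Thus $\mathfrak L_k(\Omega)=\lambda_*$.

Assume now that $\lambda_*<\mu_2$ and $\gcd(k,2N)=1$; in particular $N>k$. Let $v$ consist of the ground states of a minimal partition. Then $Q(cv)\leq0$, so all the inequalities above are equalities at the point $c$. Each $X_i$ is therefore either zero or a sine arch of length $\pi$. The values $L_j\psi^t$ and $L_{j+1}\psi^t$ are those of $\sin(s-t)$ at the ends of $I_j$. So the equality case of Lemma~\ref{lem:wedge} gives, for every $A\geq0$,
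\begin{equation}\label{eq:rigid}
\sum_iX_i(s)=A|\sin(s-t)|\text{ on }I_j\quad\Longrightarrow\quad\sum_ic_iv_i=A|\psi^t|\text{ in }W_j .
\end{equation}

As $cv\neq0$, there is at least one arch, say $A\sin(s-t)$ on $[t,t+\pi]$. If an arch ends in the interior of some $I_j$, then by construction another arch with the same amplitude starts there. Since $\gcd(k,2N)=1$, at most one of the $k$ points of $t+\pi\Z$ on the circle is a multiple of $\gamma$. Continuing in both directions, we find $\sum_iX_i=A|\sin(s-t)|$ everywhere. Hence $\sum_ic_iv_i=A|\psi^t|$ in $\Omega$, and all $c_i$ are positive.

In particular, every minimal partition covers $\Omega$ up to a null set. Applied to a choice of one component from each $E_i^t$, this shows that the $E_i^t$ are connected, so that they form a minimal partition for every $t$. Finally, on each $E_l^t$ the quotient $c_iv_i/(A|\psi^t|)$ is an indicator function in $H^1_{\mathrm{loc}}$, and is therefore constant. So the cells agree with the sets $E_l^t$ up to null sets.\qed

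\begin{remark}\label{rem:AB}
Let $n=2$, $0\in\Omega$ and $k$ be odd. In both cases above, we have found an almost regular minimal partition whose operator $T$ is equivalent to the Laplacian on functions with $f(\theta+2\pi)=-f(\theta)$. This is the Aharonov--Bohm operator with one pole at $0$. By Theorems~\ref{thm:local}(a) and~\ref{thm:index}, $\lambda_*$ is its $k$-th eigenvalue.
\end{remark}

\appendix
\section{Examples: Polygons, annuli and tori}\label{sec:examples}

We prove Corollary~\ref{cor:examples}. We use the Bessel zeros $j:=j_{3/2,1}=4.4934\ldots$ and $j_{0,2}=5.5200\ldots$, for which $j^2<20.2$ and $j_{0,2}^2>30.47$.

\subsection{Regular polygons}
Take $k=3$. By Theorem~\ref{thm:dihedral} and Remark~\ref{rem:AB}, we need $\lambda_*\leq\mu_2$ for $N=3$ and $\lambda_*<\mu_2$ for $N\geq4$. If $h$ is the inradius, the test function $J_{3/2}(jr/h)e^{3\i\theta/2}$ on the inscribed disk gives $\lambda_*\leq j^2/h^2$.

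For the unit square, the invariant eigenvalues begin with $2\pi^2$ and $10\pi^2$. Hence $\lambda_*\leq4j^2<81<10\pi^2=\mu_2$.

For $N\geq5$, let the circumradius be $1$, so that $h=\cos(\pi/N)$. Comparison with the unit disk gives $\mu_2\geq\min(j_{0,2}^2,j_{N,1}^2)=j_{0,2}^2$. For $N\geq6$ we have $\lambda_*\leq\frac43j^2<27$. For $N=5$, measure $\theta$ from an apothem and use the test function $g(r\cos\theta/h)e^{3\i\theta/2}$ in $W$, where $g(s)$ is proportional to $J_{3/2}(js)$ and $\int_0^1g^2s\,ds=1$. With $p=\frac94\int_0^1g^2s^{-1}ds\geq\frac94$, its Rayleigh quotient is
\[
\frac1{h^2}\Bigl(j^2-p\Bigl(1-\frac{\pi/5}{\tan(\pi/5)}\Bigr)\Bigr)<\frac{20.2-0.3}{0.6545}<30.41<\mu_2 .
\]

For the equilateral triangle with side $1$, Lam\'e's formulas (see~\cite{Mc}) give $\lambda_2=\lambda_3<\lambda_4=64\pi^2/3$, and the eigenspace of $\lambda_2$ contains no invariant function. Thus $\mu_2\geq64\pi^2/3$. A kite contains an equilateral triangle with side $1/2$, so $\lambda_*\leq\lambda_1(\text{kite})\leq64\pi^2/3$. Of the two mixed problems in $W$, the one with the Dirichlet condition on the apothem has the smaller energy. This follows by polarization in the bisector of the central angle of $W$; see also~\cite{Si}. Hence the kites are minimal.

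\subsection{Disks and annuli}
Let $\lambda_{s,l}$ be the $l$-th eigenvalue with angular momentum $s$. A sector of opening $2\pi/k$, with Neumann condition on its two radii, has second eigenvalue $\min(\lambda_{k/2,1},\lambda_{0,2})$. By Theorem~\ref{thm:global}, the $k$ equal sectors are minimal whenever
\begin{equation}\label{eq:sectors}
\lambda_{k/2,1}\leq\lambda_{0,2}.
\end{equation}
For the disk and $k=3$ this reads $j\leq j_{0,2}$, and we recover the value of $\mathfrak L_3$ found in~\cite{Su}.

On the annulus $a<r<1$, let $g$ be the second radial eigenfunction, with $g'(a)>0$ and hence $g'(1)>0$. The function $-\lambda_{0,2}\,g-2g'/r$ solves the radial equation with $s=2$ at the energy $\lambda_{0,2}$. It is negative at $a$ and at $1$, and positive where $g$ has its minimum. It therefore has two zeros in $(a,1)$, and $\lambda_{3/2,1}<\lambda_{2,1}<\lambda_{0,2}$. This proves \eqref{eq:sectors} for $k=3$.

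For general $k$, the radial operator is unitarily equivalent to $-d^2/dr^2+(s^2-\frac14)/r^2$ on $(a,1)$. Thus
\[
\lambda_{k/2,1}\leq\frac{\pi^2}{(1-a)^2}+\frac{k^2-1}{4a^2},\qquad\lambda_{0,2}\geq\frac{4\pi^2}{(1-a)^2}-\frac1{4a^2},
\]
and \eqref{eq:sectors} holds if $k\leq2\sqrt3\,\pi a/(1-a)$.

\subsection{Flat tori}
The proof of Theorem~\ref{thm:global} is unchanged if $\Omega$ is a flat torus and $H^1_0(\Omega)$ is replaced by $H^1(\Omega)$. The strips of width $1/k$ satisfy the PCC and have energy $k^2\pi^2$. The second Neumann eigenvalue of a strip is $\min(k^2\pi^2,4\pi^2/b^2)$, which equals $k^2\pi^2$ when $b\leq2/k$.\qed

\begin{thebibliography}{99}

\bibitem{BCCKM} G.~Berkolaiko, Y.~Canzani, G.~Cox, P.~Kuchment and J.~L.~Marzuola, \emph{Stability of spectral partitions with corners}, arXiv:2411.02378.

\bibitem{BCCM} G.~Berkolaiko, Y.~Canzani, G.~Cox and J.~L.~Marzuola, \emph{Homology of spectral minimal partitions}, arXiv:2406.04225.

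\bibitem{BCHS} G.~Berkolaiko, G.~Cox, B.~Helffer and M.~Persson Sundqvist, \emph{Computing nodal deficiency with a refined Dirichlet-to-Neumann map}, J. Geom. Anal. 32 (2022); arXiv:2201.06667.

\bibitem{BCM} G.~Berkolaiko, G.~Cox and J.~L.~Marzuola, \emph{Nodal deficiency, spectral flow, and the Dirichlet-to-Neumann map}, Lett. Math. Phys. 109 (2019).

\bibitem{BKS} G.~Berkolaiko, P.~Kuchment and U.~Smilansky, \emph{Critical partitions and nodal deficiency of billiard eigenfunctions}, Geom. Funct. Anal. 22 (2012).

\bibitem{BB} B.~Bogosel and V.~Bonnaillie-No\"el, \emph{Minimal partitions for $p$-norms of eigenvalues}, Interfaces Free Bound. 20 (2018); arXiv:1612.07296.

\bibitem{BHHO} V.~Bonnaillie-No\"el, B.~Helffer and T.~Hoffmann-Ostenhof, \emph{Aharonov--Bohm Hamiltonians, isospectrality and minimal partitions}, J. Phys. A 42 (2009).

\bibitem{BHV} V.~Bonnaillie-No\"el, B.~Helffer and G.~Vial, \emph{Numerical simulations for nodal domains and spectral minimal partitions}, ESAIM Control Optim. Calc. Var. 16 (2010).

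\bibitem{BL} V.~Bonnaillie-No\"el and C.~L\'ena, \emph{Spectral minimal partitions for a family of tori}, Exp. Math. 26 (2017); arXiv:1503.04545.

\bibitem{CL} L.~A.~Caffarelli and F.-H.~Lin, \emph{An optimal partition problem for eigenvalues}, J. Sci. Comput. 31 (2007).

\bibitem{CTV} M.~Conti, S.~Terracini and G.~Verzini, \emph{A variational problem for the spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J. 54 (2005).

\bibitem{CJM} G.~Cox, C.~K.~R.~T.~Jones and J.~L.~Marzuola, \emph{Manifold decompositions and indices of Schr\"odinger operators}, Indiana Univ. Math. J. 66 (2017).

\bibitem{Fr} L.~Friedlander, \emph{Some inequalities between Dirichlet and Neumann eigenvalues}, Arch. Rational Mech. Anal. 116 (1991).

\bibitem{HHHN} B.~Helffer, M.~Hoffmann-Ostenhof, T.~Hoffmann-Ostenhof and N.~Nadirashvili, \emph{Spectral theory for the dihedral group}, Geom. Funct. Anal. 12 (2002).

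\bibitem{HH} B.~Helffer and T.~Hoffmann-Ostenhof, \emph{Minimal partitions for anisotropic tori}, J. Spectr. Theory 4 (2014); arXiv:1509.04622.

\bibitem{HHT} B.~Helffer, T.~Hoffmann-Ostenhof and S.~Terracini, \emph{Nodal domains and spectral minimal partitions}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009).

\bibitem{HHT2} B.~Helffer, T.~Hoffmann-Ostenhof and S.~Terracini, \emph{On spectral minimal partitions: the case of the sphere}, arXiv:0903.3326.

\bibitem{HS} B.~Helffer and M.~Persson Sundqvist, \emph{Spectral flow for pair compatible equipartitions}, arXiv:2007.12422.

\bibitem{KKM} B.~Knaster, C.~Kuratowski and S.~Mazurkiewicz, \emph{Ein Beweis des Fixpunktsatzes f\"ur $n$-dimensionale Simplexe}, Fund. Math. 14 (1929).

\bibitem{Mc} B.~J.~McCartin, \emph{Eigenstructure of the equilateral triangle, Part I: The Dirichlet problem}, SIAM Rev. 45 (2003).

\bibitem{Si} B.~Siudeja, \emph{On mixed Dirichlet--Neumann eigenvalues of triangles}, Proc. Amer. Math. Soc. 144 (2016).

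\bibitem{Su} M.~Sundqvist, \emph{The Y-partition is the optimal three-partition for the disc and the harmonic oscillator}, arXiv:2609.21964.

\end{thebibliography}

\end{document}
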